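\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tR}{\widetilde{\mathbb{R}}}
\newcommand{\gst}{\gamma_4^{\mathrm{st}}}
\newcommand{\mK}{\overline{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HFred}{\mathrm{HF}_{\mathrm{red}}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\CFK}{CFK}
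\DeclareMathOperator{\HFK}{HFK}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pin}{Pin}

\begin{document}

\title{Spin fillings and the non-orientable slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new lower bound for the non-orientable slice genus $\gamma_4$ and for its stable version, in terms of $\sigma$, $\upsilon$, $V_0$ and a torsion order in knot Floer homology.
It shows that $\frac23(k-2)n\le\gamma_4(nT_{2k,2k+1})\le kn$. For these knots the bounds of Golla--Marengon and Ozsv\'ath--Stipsicz--Szab\'o are trivial, and the involutive bound does not grow with $n$.
We also show that the stable non-orientable genus is a norm on an infinite-rank subgroup of the concordance group.
The main tool is a $10/8$-type inequality for spin fillings which depends only on the Heegaard Floer homology of the boundary.
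\end{abstract}

\maketitle

\section{Introduction}

The non-orientable slice genus $\gamma_4(K)$ of a knot $K\subset S^3$ is the least first Betti number of a smooth non-orientable surface in $B^4$ bounded by $K$.
It is subadditive. Hence the stable genus $\gst(K)=\lim_n\gamma_4(nK)/n$ exists, satisfies $\gamma_4(nK)\ge n\gst(K)$, and is a seminorm on the concordance group $\mathcal C$.

Batson~\cite{Bat} proved that $\gamma_4$ is unbounded. Golla and Marengon~\cite{GM} refined his bound to
\begin{equation}\label{e:GM}
\gamma_4(K)\ge\frac{\sigma(K)}2-\varphi(K),\qquad \varphi(K)=\min_{s\ge0}\{s+2V_s(\mK)\},
\end{equation}
where $\mK$ is the mirror of $K$. They deduced the same bound for $\gst$ with $\omega(K)=\lim_n\varphi(nK)/n$ in place of $\varphi(K)$.
Both statements follow (see Proposition~\ref{p:compare}) from the inequality of Ozsv\'ath, Stipsicz and Szab\'o~\cite{OSS}
\begin{equation}\label{e:OSS}
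\gamma_4(K)\ge\left|\frac{\sigma(K)}2-\upsilon(K)\right|.
\end{equation}
Ballinger~\cite{Bal} and Daemi and Scaduto~\cite{DS} later found other additive invariants that can play the role of $\upsilon$.
Binns, Kang, Simone and Tru\"ol~\cite{BKST} obtained a non-additive bound from involutive knot Floer homology. It can be much larger than~\eqref{e:OSS}, but it stays bounded along the multiples of a fixed knot, so it says nothing about $\gst$.

Our bound uses one further invariant. Let $m(K)$ be the least $m\ge0$ such that $U^m$ annihilates the reduced Floer homology of large odd surgeries on $K$, in the spin structure. For instance, $m(K)=0$ if $K$ is an L-space knot. Set
\[
\psi(K)=\frac{\max\{\sigma(K)/2,\,\upsilon(K)\}+2V_0(K)-2m(K)-2}{m(K)+3/2}.
\]

\begin{theorem}\label{t:main}
Every knot $K\subset S^3$ satisfies
\[
\gamma_4(K)\ \ge\ \gst(K)\ \ge\ \max\left\{\left|\frac{\sigma(K)}2-\upsilon(K)\right|,\ \psi(K)\right\}.
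\]
\end{theorem}

The first entry of the maximum is~\eqref{e:OSS}; the second is new. Note that $V_0(K)$ enters $\psi$ with a positive sign, whereas the $V_s(\mK)$ enter~\eqref{e:GM} with a negative one. We write
\[
\rho(K)=\upsilon(K)+2V_0(K),
\]
which is a non-negative integer.

\begin{corollary}\label{c:torus}
If $K$ is an L-space knot, then $\gst(K)\ge\frac23(\rho(K)-2)$. For all $k,n\ge1$,
\[
\tfrac23(k-2)\,n\ \le\ \gamma_4(nT_{2k,2k+1})\ \le\ kn.
\]
\end{corollary}

For these torus knots~\eqref{e:GM} and~\eqref{e:OSS} give nothing, and to our knowledge it was not known for any $k$ that $\gamma_4(nT_{2k,2k+1})$ is unbounded in $n$.

Theorem~\ref{t:main} is a special case of a bound for connected sums. Here $\Ord(J)$ denotes the torsion order of the unoriented knot Floer homology of $J$, as in~\cite{GoM}.

\begin{theorem}\label{t:sums}
Let $K=J\#K_1\#\cdots\#K_n$, and let $m$ be an integer with $2m\ge\Ord(J)$ and $m\ge m(K_i)$ for all $i$. Then
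\[
\Big(m+\frac32\Big)\gamma_4(K)\ \ge\ \max\Big\{\frac{\sigma(K)}2-\upsilon(K),\,0\Big\}+\sum_{i=1}^n\big(\rho(K_i)-2m-2\big)-10(m+1).
\]
\end{theorem}

Varying $m$, we find that no finite list of additive invariants accounts for the stable genus.

\begin{theorem}\label{t:norm}
For all $j\ge1$ and all integers $a_1,\dots,a_j$,
\[
\gst\big(a_1T_{8,9}\,\#\,a_2T_{16,17}\,\#\cdots\#\,a_jT_{8j,8j+1}\big)\ \ge\ \frac{|a_j|}{j}.
\]
Hence $\gst$ is a norm on a subgroup $\Z^\infty\subset\mathcal C$. In particular, for any finite set of homomorphisms $\mathcal C\to\Q$, there is a connected sum of torus knots on which they all vanish and whose stable genus is positive.
\end{theorem}

To prove these results we turn a surface bounded by a connected sum into a spin filling of the sum of large \emph{positive} surgeries on the summands. We then apply the following inequality.

\begin{theorem}\label{t:spin}
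Let $W$ be a compact, connected, smooth spin $4$-manifold with $b_1(W)=0$, whose boundary $(Y,\s)$ is a rational homology sphere. If $U^m\cdot\HFred(Y,\s;\Z/2)=0$, then
\[
-\frac{\sigma(W)}4-d(Y,\s)\ \le\ 4(m+1)\left\lceil\frac{b_2^+(W)}2\right\rceil+2m.
\]
\end{theorem}

For $Y=S^3$ this is Furuta's $10/8$ theorem~\cite{Fur}, up to an additive constant. The closest earlier result with boundary is Manolescu's inequality~\cite{Man14}. His boundary term $\kappa(Y)$ is defined by equivariant K-theory, and has been studied mainly for Seifert and plumbed manifolds~\cite{Ue,Hak}. What we gain is that $d$ is additive and that $m$ does not grow under connected sums.

We do not obtain the constant that one would hope for. The natural guess is that $\frac23$ can be replaced by $1$ in Corollary~\ref{c:torus}, which would determine $\gst(T_{2k,2k+1})$ up to an error of $2$. This remains open; see Question~\ref{q:sharp}.

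\subsubsection*{Organisation of the paper}
Section~\ref{s:background} collects the results that we quote.
We construct the spin filling in Section~\ref{s:construction} and prove Theorem~\ref{t:spin} in Section~\ref{s:spin}.
Theorems~\ref{t:main} and~\ref{t:sums} are proved in Section~\ref{s:bound}.
Section~\ref{s:comparison} compares them with earlier bounds, and Section~\ref{s:examples} treats the torus knots.

\section{Correction terms and torsion orders}\label{s:background}

All surfaces are smooth and connected, and Floer homology has coefficients in $\F=\Z/2$. We have $\sigma(T_{2,3})=-2$ and $\upsilon(T_{2,3})=-1$.

The normal Euler number $e(F)$ of a surface $F\subset B^4$ bounded by a knot is normalised as in~\cite{Bat,GM}: capping $F$ with the core of an $N$-framed $2$-handle gives a closed surface with normal Euler number $e(F)+N$. Thus the standard M\"obius band bounded by $T_{2,2l+1}$ has $e=-4l-2$.

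\begin{theorem}[\cite{GL}, {\cite[Theorem 1.1]{OSS}}]\label{t:euler}
If $F\subset B^4$ has boundary $K$, then
\[
\left|\frac{\sigma(K)}2-\frac{e(F)}4\right|\le\frac{b_1(F)}2\qquad\text{and}\qquad\left|\upsilon(K)-\frac{e(F)}4\right|\le\frac{b_1(F)}2.
\]
\end{theorem}

We view the knot Floer complex $\CFK(K)$~\cite{OSknot} as a finitely generated free complex over $\F[\cU,\cV]$ with a bigrading $(\gr_w,\gr_z)$. The variables $\cU$ and $\cV$ have degrees $(-2,0)$ and $(0,-2)$, and the Alexander grading is $A=(\gr_w-\gr_z)/2$. Connected sums correspond to tensor products, and mirrors to duals.

The part $A_s(K)$ of $\CFK(K)$ in Alexander grading $s$ is a complex over $\F[U]$, where $U=\cU\cV$. The largest $\gr_w$ of a non-torsion class in $H_*(A_s(K))$ is $-2V_s(K)$. We define $m(K)$ as the least $m\ge 0$ such that $U^m$ kills the torsion of $H_*(A_0(K))$. By the next theorem this agrees with the description in the introduction.

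\begin{theorem}[\cite{OSknot,NW}]\label{t:large}
Let $N>2g(K)$ be odd, and let $\s$ be the spin structure on $S^3_N(K)$. Then $\HFred(S^3_N(K),\s)$ is isomorphic to the torsion submodule of $H_*(A_0(K))$, and
\[
d(S^3_N(K),\s)=\frac{N-1}4-2V_0(K).
\]
\end{theorem}

Setting $\cU=\cV=t$ gives the unoriented complex $\CFK'(K)$ of~\cite{OSS}, graded by $(\gr_w+\gr_z)/2$. Its homology $\HFK'(K)$ has rank one over $\F[t]$. The largest degree of a non-torsion class is $\upsilon(K)$, and $\Ord(K)$ is the least $r\ge0$ such that $t^r$ kills the torsion.

The rings $\F[t]$ and $\F[U]$ are principal ideal domains. By duality and the K\"unneth formula, $\Ord$ is therefore unchanged by mirroring, and $\Ord(K\#K')=\max\{\Ord(K),\Ord(K')\}$. Likewise, for rational homology spheres, the condition $U^m\cdot\HFred=0$ is preserved by orientation reversal and by connected sums. Recall also that $d$ is additive and changes sign with the orientation.

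Finally, let $G=\Pin(2)=S^1\cup\mathbf jS^1\subset\HH$. Let $\tR$ be the sign representation of $G/S^1$, and write $S^V$ for the one-point compactification of a representation $V$.

\begin{theorem}\label{t:swf}
Let $W$ and $(Y,\s)$ be as in Theorem~\ref{t:spin}. There are integers $\ell,c\ge0$, a pointed $G$-CW complex $Z$, and pointed $G$-maps
\[
S^{\ell\tR}\xrightarrow{\ \iota\ }Z\xrightarrow{\ f\ }S^{(\ell+b_2^+(W))\tR\,\oplus\,c\HH}
\]
such that:
\begin{enumerate}
\item $f\circ\iota$ is $G$-homotopic to the map induced by a linear inclusion;
\item the Borel homology $\widetilde H^{S^1}_*(Z;\F)$ is isomorphic, as a graded $\F[U]$-module, to $\HF^+(-Y,\s)$ with all degrees raised by $\ell+4c-\sigma(W)/4$.
\end{enumerate}
\end{theorem}

Here $Z$ is a suspension of Manolescu's Conley index for $-Y$, and $\iota$ is the inclusion of its $S^1$-fixed set. The map $f$ is the relative Bauer--Furuta map of the punctured $W$, seen as a cobordism from $-Y$ to $S^3$; see~\cite[Section 3.6]{Man16}, \cite[Section 4]{Man14} and~\cite{Kha}. Part (2) combines the main theorem of~\cite{LM} with the equivalence of monopole and Heegaard Floer homology~\cite{KLT,CGH}. The absolute gradings are matched in~\cite{CG,HR,Ram}.

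\section{Construction of the spin filling}\label{s:construction}

The techniques of this section are classical. Modifying characteristic surfaces in order to obstruct slice surfaces goes back to Kervaire and Milnor~\cite{KM} and, in the non-orientable case, to Yasuhara~\cite{Yas}. We need to keep track of $b_2^+$.

Let $X$ be a compact, oriented, simply connected $4$-manifold. A closed surface $S$ in its interior is \emph{characteristic} if $S\cdot\alpha\equiv\alpha\cdot\alpha\pmod2$ for all $\alpha\in H_2(X;\Z)$.
To such a surface Guillou and Marin~\cite{GuM} associate a function $q\colon H_1(S;\F)\to\Z/4$ satisfying $q(y+z)=q(y)+q(z)+2\,y\cdot z$. (Their construction does not use that $X$ is closed.)

We only need its value on a two-sided simple closed curve $a$. Let $\Delta\subset X$ be a generic embedded disc bounded by $a$ and normal to $S$ along $a$. Let $o(\Delta)\in\Z$ be the obstruction to extending the normal field of $a$ in $S$ to a nowhere zero normal field of $\Delta$. Then
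\begin{equation}\label{e:q}
q(a)=2\big(o(\Delta)+\#(\operatorname{int}\Delta\cap S)\big)\pmod 4.
\end{equation}

Write $h(S)=\dim H_1(S;\F)$. The Brown invariant $\beta(S)\in\Z/8$ is defined by
\begin{equation}\label{e:gauss}
\sum_{y}(\sqrt{-1})^{q(y)}=2^{h(S)/2}\,e^{\pi\sqrt{-1}\,\beta(S)/4}.
\end{equation}
It is additive under connected sums, and it is unchanged on passing to $y^\perp/y$ when $q(y)=0$. The two standard projective planes in $S^4$ have normal Euler numbers $\pm2$, and their Brown invariants are $1$ and $-1$, in some order.

\begin{lemma}\label{l:surgery}
Let $S\subset X$ be characteristic, with $\beta(S)=0$. Then the connected sum of $X$ with $h(S)/2$ sphere bundles over $S^2$ contains an embedded characteristic sphere of self-intersection $e(S)$.
\end{lemma}

\begin{proof}
We use induction on $h(S)$. If $h(S)>0$, then the sum in~\eqref{e:gauss} is a real number greater than $1$, so $q(y)=0$ for some $y\ne0$. Since $y\cdot y\equiv q(y)\pmod 2$, the class $y$ is represented by a two-sided, non-separating simple closed curve $a$.

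Choose $\Delta$ as above. Choose a tubular neighbourhood $S^1\times D^3$ of $a$ that meets $S$ in $S^1\times D^1$, and meets $\Delta$ in the product of $S^1$ with the radius ending at a point $p$ of the equator. Replace $(S^1\times D^3,S^1\times D^1)$ with $(D^2\times S^2,D^2\times S^0)$, and call the result $(X',S')$. As $X$ is simply connected, $X'$ is the connected sum of $X$ with a sphere bundle over $S^2$.

The group $H_2(X';\Z)$ is generated by:
\begin{itemize}
\item the classes of $X$, represented away from $a$;
\item the sphere $\{0\}\times S^2$, which has square $0$ and meets $S'$ twice;
\item the sphere obtained by capping off $\Delta$ with $D^2\times\{p\}$, which has square $\pm o(\Delta)$ and meets $S'$ in $\operatorname{int}\Delta\cap S$.
\end{itemize}
By~\eqref{e:q} and $q(a)=0$, the surface $S'$ is characteristic.

The constant normal field of $S^1\times D^1$ in the direction of $p$ extends over $D^2\times S^0$, so $e(S')=e(S)$. Membranes for curves in $S\setminus a$ can be chosen disjoint from $a$, so the form of $S'$ is the one induced on $y^\perp/y$. Thus $\beta(S')=0$ and $h(S')=h(S)-2$.
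\end{proof}

\begin{proposition}\label{p:filling}
Suppose that $K_1\#\cdots\#K_n$ bounds a surface $F\subset B^4$, where $n\ge1$. For all sufficiently large odd $N_1,\dots,N_n$, the manifold $Y=\#_i\,S^3_{N_i}(K_i)$ bounds a simply connected spin $4$-manifold $W$ with
\[
b_2^+(W)\le\frac{b_1(F)}2+n+1\qquad\text{and}\qquad-\sigma(W)\ge e(F)-8+\sum_i(N_i-1).
\]
\end{proposition}

\begin{proof}
Let $X$ be obtained from $B^4$ by attaching $2$-handles along the split link $K_1\sqcup\dots\sqcup K_n$, with framings $N_i$. Then $\partial X=Y$ and $b_2^+(X)=\sigma(X)=n$.

Join $F$ to the split link by the standard planar cobordism, and add the cores of the handles. We get a closed surface with $h=b_1(F)$ and normal Euler number $e(F)+\sum N_i$. It is characteristic, because its intersection with the $i$-th generator of $H_2(X;\Z)$ is $N_i$ modulo $2$.

After summing with at most four standard projective planes, we obtain a characteristic surface $S$ with $\beta(S)=0$ and
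\[
h(S)\le b_1(F)+4,\qquad e(S)\ge e(F)-8+\sum_iN_i.
\]
For large $N_i$ we have $e(S)>0$.

Apply Lemma~\ref{l:surgery}, and then blow up $e(S)-1$ points on the resulting sphere. Its proper transform is a characteristic sphere of square $+1$, so the ambient manifold splits as $W\#\mathbb{CP}^2$. The manifold $W$ is simply connected. Its intersection form is the orthogonal complement of a characteristic vector, hence even, and so $W$ is spin. Finally,
\[
b_2^+(W)=n+\frac{h(S)}2-1,\qquad\sigma(W)=n-e(S).\qedhere
\]
\end{proof}

\section{An inequality for spin fillings}\label{s:spin}

In this section we prove Theorem~\ref{t:spin}. As in the work of Furuta~\cite{Fur} and Bryan~\cite{Bry}, we pull back a K-theoretic Thom class and evaluate at $\mathbf j$. The new step is to use \emph{connective} K-theory. Its Adams resolution has layers made of mod $2$ cohomology, and Floer homology controls these layers.

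Let $C=\langle\mathbf j\rangle\cong\Z/4$, and let $L$ be the character of $C$ sending $\mathbf j$ to $\sqrt{-1}$. As real representations of $C$, we have $\HH\cong L\oplus L$ and $2\tR\cong L^{\otimes 2}$. For a spectrum $E$ and a pointed $C$-space $Z$, we write $E^*_C(Z)$ for the reduced $E$-cohomology of $EC_+\wedge_CZ$. Ordinary cohomology is reduced, with coefficients in $\F$, and is written $H^*_C(Z)$; we use the same notation for other groups.

\subsection{Ordinary cohomology}
Recall that the cohomology ring of $BC$ is $\F[a,x]/(a^2)$. Here $x=c_1(L)$, and $a$ is the class of the double cover $B\{\pm1\}\to BC$.

\begin{lemma}\label{l:kill}
Let $Z$ be a pointed $G$-CW complex, and suppose that $U^m\cdot H^p_{S^1}(Z)=0$ for all $p<D$. Then $x^{2m}\cdot H^p_C(Z)=0$ whenever $p+2m<D$.
\end{lemma}

\begin{proof}
The generator of $H^1(B\{\pm1\};\F)$ restricts non-trivially to the fibre of the circle bundle $B\{\pm1\}\to BS^1$. By the Leray--Hirsch theorem,
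\[
H^p_{\{\pm1\}}(Z)\cong H^p_{S^1}(Z)\oplus H^{p-1}_{S^1}(Z),
\]
compatibly with $U$. The classes $x$ and $U$ have the same restriction to $B\{\pm1\}$. So $x^m$ kills $H^p_{\{\pm1\}}(Z)$ for $p<D$.

Now let $\eta\in H^p_C(Z)$ with $p+2m<D$, and consider the Gysin sequence
\[
H^{*-1}_C(Z)\xrightarrow{\ a\ }H^*_C(Z)\longrightarrow H^*_{\{\pm1\}}(Z).
\]
It gives $x^m\eta=a\eta'$, with $\eta'$ of degree $p+2m-1<D$. For the same reason $x^m\eta'=a\eta''$. Hence $x^{2m}\eta=a^2\eta''=0$.
\end{proof}

\subsection{Connective K-theory}
Let $ku$ be connective complex K-theory. We have $\pi_*ku=\Z[v]$, and $v$ has cohomological degree $-2$. Put $\fm=(2,v)$. We use the complex orientation with formal group law $y+z-vyz$.

The Gysin sequence of $BC\to\mathbb{CP}^\infty$ gives
\[
R:=ku^*(BC)=\Z[v][[x]]\Big/\Big(\frac{1-(1-vx)^4}{v}\Big),
\]
where $x$ is the Euler class of $L$; it reduces to the class $x$ above. In particular $R$ is concentrated in even degrees. The Euler class of $L^{\otimes 2}$ is $w=2x-vx^2$.

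\begin{lemma}\label{l:valuation}
For all $N,b\ge0$, we have $x^Nw^b\notin\fm^{b+1}R$.
\end{lemma}

\begin{proof}
Sending $v\mapsto1$ and $x\mapsto1-\sqrt{-1}$ defines a ring homomorphism $R\to\Z_2[\sqrt{-1}]$, where $\Z_2$ denotes the $2$-adic integers. Compose it with the valuation of the target for which $1-\sqrt{-1}$ has value $1$, and call the result $\nu$. Then $\nu(v)=0$, $\nu(x)=1$ and $\nu(2)=\nu(w)=2$.

An element of degree $2p\ge0$ is divisible by $x^p$, so it has $\nu\ge p$. An element of $\fm^rR$ of degree $2p$ is a sum of terms $2^{r-i}v^iy_i$, with $0\le i\le r$ and $y_i$ of degree $2(p+i)$. It therefore has
\[
\nu\ge\min_i\{2(r-i)+p+i\}=p+r.
\]
The element $x^Nw^b$ has $p=N+b$ and $\nu=p+b$.
\end{proof}

The next lemma describes the standard Adams resolution of $ku$, in the category of $ku$-module spectra~\cite{EKMM}.

\begin{lemma}\label{l:tower}
There is a tower of $ku$-modules $ku=P_0\leftarrow P_1\leftarrow P_2\leftarrow\cdots$ such that:
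\begin{enumerate}
\item the cofibre of $P_{r+1}\to P_r$ is $\bigvee_{i=0}^r\Sigma^{2i}H\F$;
\item if $ku^*_C(Z)$ vanishes in odd degrees, then $(P_r)^{2p}_C(Z)\to ku^{2p}_C(Z)$ has image in $\fm^r\cdot ku^*_C(Z)$ for every $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $P_r$ inductively, so that $\pi_*P_r\to\pi_*ku$ is an isomorphism onto $\fm^r$. Given $P_r$, let
\[
B_r=\bigvee_{i=0}^r\Sigma^{2i}ku\longrightarrow P_r
\]
represent the generators $g_i=2^{r-i}v^i$, and let $B'_r$ be its fibre. The module $\pi_*B'_r$ of relations is free on the elements $vg_{i-1}-2g_i$. So $B'_r$ is a finite wedge of even suspensions of $ku$.

The reduction map $B_r\to\bigvee_i\Sigma^{2i}H\F$ kills these relations. It is therefore null on $B'_r$, and it extends over $P_r$. The extension induces the projection $\fm^r\to\fm^r/\fm^{r+1}$ on homotopy groups, and we let $P_{r+1}$ be its fibre. This proves (1).

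In the situation of (2), $(B'_r)^*_C(Z)$ vanishes in odd degrees. So every class of even degree in $(P_r)^*_C(Z)$ comes from $B_r$, and its image in $ku^*_C(Z)$ is a combination of the $g_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:spin}}
Take $Z$, $\iota$, $f$, $\ell$ and $c$ from Theorem~\ref{t:swf}, and put $b=\lceil b_2^+(W)/2\rceil$. Suspending everything by $\tR$ if necessary, we may assume that $\ell$ is even. Composing $f$ with an inclusion if necessary, we may assume that its target is $S^V$, where
\[
V=\ell\tR\oplus2b\tR\oplus c\HH.
\]
As a representation of $C$, each of these three summands is complex. Set
\[
n_0=\dim V=\ell+2b+4c,\qquad D=\ell+4c-\frac{\sigma(W)}4-d(Y,\s).
\]
By Theorem~\ref{t:swf}(2), the infinite tower of $H^*_{S^1}(Z)$ starts in degree $D$, and the torsion is dual to $\HFred(-Y,\s)$. So Lemma~\ref{l:kill} applies to $Z$ and $D$.

Suppose that the inequality of the theorem fails. This means that
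\begin{equation}\label{e:contra}
D>n_0+(4m+2)b+2m.
\end{equation}
Let $\xi\in ku^{n_0}_C(Z)$ be the pull-back under $f$ of the Thom class of $V$. We claim that $x^{2mr}\xi$ lifts to $(P_r)^*_C(Z)$ for $r=0,\dots,b+1$.

This is clear for $r=0$. Let $\xi_r$ be a lift, for some $r\le b$. By Lemma~\ref{l:tower}(1), the obstruction to lifting $\xi_r$ further is its image in
\[
\bigoplus_{i=0}^rH_C^{n_0+4mr+2i}(Z).
\]
All the degrees here are at most $n_0+(4m+2)b$. By~\eqref{e:contra} and Lemma~\ref{l:kill}, the obstruction is killed by $x^{2m}$. The maps in the tower are $ku$-linear, so $x^{2m}\xi_r$ lifts to $P_{r+1}$. This proves the claim.

The module $ku^*_C(S^{\ell\tR})$ is free over $R$ on a Thom class $\theta$ of even degree. By Theorem~\ref{t:swf}(1), $\iota^*\xi$ is $\theta$ times the Euler class of $2b\tR\oplus c\HH$; that is, $\iota^*\xi=w^bx^{2c}\theta$. The claim for $r=b+1$ and Lemma~\ref{l:tower}(2) now give
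\[
x^{2m(b+1)+2c}\,w^b\in\fm^{b+1}R.
\]
This contradicts Lemma~\ref{l:valuation}.\qed

\section{The bound on the non-orientable genus}\label{s:bound}

We first combine the two previous sections.

\begin{proposition}\label{p:euler}
Suppose that $K_1\#\cdots\#K_n$ bounds a surface $F\subset B^4$, where $n\ge1$, and that $m\ge m(K_i)$ for all $i$. Then
\[
\frac{e(F)}4+2\sum_{i=1}^nV_0(K_i)\le(m+1)\big(b_1(F)+2n+6\big).
\]
\end{proposition}

\begin{proof}
Take $Y$ and $W$ from Proposition~\ref{p:filling}, with $N_i>2g(K_i)$. Since the $N_i$ are odd, $Y$ has a unique spin structure $\s$. By Theorem~\ref{t:large} and the K\"unneth formula, $U^m$ kills $\HFred(Y,\s)$, and
\[
-\frac{\sigma(W)}4-d(Y,\s)\ge\frac{e(F)}4-2+2\sum_iV_0(K_i).
\]
On the other hand, $4\lceil b_2^+(W)/2\rceil\le2b_2^+(W)+2\le b_1(F)+2n+4$. Theorem~\ref{t:spin} gives
\[
\frac{e(F)}4-2+2\sum_iV_0(K_i)\le(m+1)\big(b_1(F)+2n+4\big)+2m.\qedhere
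\]
\end{proof}

\begin{remark}
Some dependence on $m$ is necessary. The mirror of $T_{2,2l+1}$ has $V_0=0$ and bounds a M\"obius band with $e=4l+2$.
\end{remark}

To treat the summand $J$ in Theorem~\ref{t:sums}, we add a long two-stranded torus knot to it. This converts $V_0$ and $m$ into their unoriented counterparts.

\begin{lemma}\label{l:long}
For every knot $J$ and all sufficiently large $l$,
\[
m(J\#T_{2,2l+1})\le\left\lceil\frac{\Ord(J)}2\right\rceil\qquad\text{and}\qquad2V_0(J\#T_{2,2l+1})\ge l-\upsilon(J).
\]
\end{lemma}

\begin{proof}
Fix a homogeneous basis of $\CFK(J)$, and take $l\ge|A(\mathbf z)|$ for every basis element $\mathbf z$.

The complex $\CFK(T_{2,2l+1})$ has generators $\bx_0,\dots,\bx_l$ and $\by_1,\dots,\by_l$, with $\partial\by_i=\cU\bx_{i-1}+\cV\bx_i$. The map $\bx_i\mapsto\cU^i\cV^{l-i}$ preserves both gradings, and exhibits this complex as a free resolution of the ideal $(\cU,\cV)^l$. So $\CFK(J\#T_{2,2l+1})$ is the cone of an injective chain map with cokernel $(\cU,\cV)^l\CFK(J)$, and is quasi-isomorphic to this cokernel.

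It follows that $A_0(J\#T_{2,2l+1})$ is quasi-isomorphic to the complex $E$ spanned over $\F$ by the elements
\[
\cU^i\cV^j\mathbf z\qquad\text{with}\qquad i,j\ge0,\quad i-j=A(\mathbf z),\quad i+j\ge l.
\]
By the choice of $l$, each integer $r\ge l$ with $r\equiv A(\mathbf z)\pmod2$ equals $i+j$ for exactly one such pair. Hence setting $\cU=\cV=t$ identifies $E$ with the span of the elements $t^r\mathbf z$ with $r\ge l$ and $r+A(\mathbf z)$ even. This identification preserves degrees and sends $U$ to $t^2$.

The differential of $\CFK'(J)$ preserves the parity of $r+A(\mathbf z)$. So $E$ is a direct summand of $t^l\CFK'(J)$ as a complex over $\F[t^2]$. Thus $H_*(E)$ is a summand of $\HFK'(J)$, with degrees lowered by $l$. Its torsion is killed by $t^{\Ord(J)}$, and its non-torsion classes have degree at most $\upsilon(J)-l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sums}]
Let $F$ be a surface bounded by $K$, and write $h=b_1(F)$ and $e=e(F)$. Take $l$ as in Lemma~\ref{l:long}, and put $K_0=J\#T_{2,2l+1}$, so that $m(K_0)\le m$.

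The boundary sum of $F$ with the standard M\"obius band of $T_{2,2l+1}$ is bounded by $K_0\#K_1\#\cdots\#K_n$. It has first Betti number $h+1$ and normal Euler number $e-4l-2$. Proposition~\ref{p:euler}, applied to these $n+1$ summands, and Lemma~\ref{l:long} give
\[
\frac{e-4l-2}4+l-\upsilon(J)+2\sum_{i=1}^nV_0(K_i)\le(m+1)(h+2n+9).
\]
Therefore
\begin{equation}\label{e:key}
\frac e4-\upsilon(J)+2\sum_{i=1}^nV_0(K_i)\le(m+1)\,h+(m+1)(2n+10).
\end{equation}
By Theorem~\ref{t:euler}, $e/4\ge\max\{\sigma(K)/2,\upsilon(K)\}-h/2$. Substituting this and $\upsilon(J)=\upsilon(K)-\sum_i\upsilon(K_i)$ into~\eqref{e:key} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Theorem~\ref{t:sums} to $nK$, with $J$ the unknot, $K_i=K$ and $m=m(K)$. Dividing by $n$ and letting $n\to\infty$ gives $\gst(K)\ge\psi(K)$. The other entry of the maximum comes from~\eqref{e:OSS}, since $\sigma$ and $\upsilon$ are additive.
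\end{proof}

\section{Comparison with earlier bounds}\label{s:comparison}

We include a proof of the following standard inequality. It shows that Theorem~\ref{t:main} contains both bounds of~\cite{GM}.

\begin{proposition}\label{p:compare}
For every knot $K$ and every $s\ge0$, we have $\upsilon(K)\ge-s-2V_s(K)$. Consequently $\rho(K)\ge0$ and $\upsilon(K)\le\omega(K)\le\varphi(K)$.
\end{proposition}

\begin{proof}
The complex $A_s(K)$ contains a non-torsion cycle of bidegree $(-2V_s,-2V_s-2s)$. After inverting $\cU$ and $\cV$, the complex $\CFK(K)$ is homotopy equivalent to a free module of rank one, and this cycle is a generator. So its image in $\CFK'(K)$ is non-torsion, and it has degree $-2V_s-s$.

Taking $s=0$ gives $\rho\ge0$. Applying the inequality to $\mK$ gives $\upsilon\le\varphi$. The rest follows because $\upsilon$ is additive and $\varphi$ is subadditive~\cite{GM}.
\end{proof}

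For L-space knots, Theorem~1.1 of~\cite{BKST} gives $\gamma_4(K)\ge k-1$ under the hypothesis of the next proposition. We get a bound of the same order for the stable genus.

\begin{proposition}\label{p:stretch}
Every L-space knot $K$ satisfies $\gst(K)\ge\frac23(\rho(K)-2)$. If its symmetrised Alexander polynomial $\sum a_it^i$ has $a_0=-1$ and $a_1=\dots=a_{k-1}=0$, then $\gst(K)\ge\frac23(k-2)$.
\end{proposition}

\begin{proof}
Since $m(K)=0$, we have $\psi(K)\ge\frac23(\rho(K)-2)$, and Theorem~\ref{t:main} gives the first statement.

For an L-space knot, $V_s-V_{s+1}=\sum_{i>s}a_i$ for $s\ge0$~\cite{OSlens}. As the coefficients sum to $1$, this difference equals $1$ for $0\le s<k$. So $V_k=V_0-k$, and Proposition~\ref{p:compare} with $s=k$ gives $\rho(K)\ge k$.
\end{proof}

\begin{remark}\label{r:others}
Let $T=T_{2k,2k+1}$. Using Lemma~\ref{l:torus} below, we review what the earlier bounds give for $nT$.
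\begin{enumerate}
\item Since $\sigma(T)/2=\upsilon(T)$, the bounds~\eqref{e:GM} and~\eqref{e:OSS} are trivial for $nT$ and its mirror. So are those of~\cite{Bal,DS}, which are additive and agree with~\eqref{e:OSS} on torus knots~\cite{Sat}.
\item The involution on $\HFK'(nT)$ is the identity modulo torsion, and the torsion is killed by $t^k$. So the invariants of~\cite{BKST} differ from $\upsilon(nT)$ by an amount depending only on $k$, and their bound does not grow with $n$.
\item The double branched cover of $T$ bounds a negative definite plumbing. It also bounds the double cover of Batson's surface, which has $b_1=k$ and $e=-2k(2k+1)$; this cover is positive definite by~\cite{GL}. Hence an invariant of the branched cover of $nT$ vanishes if it lies between $-b_2^+$ and $b_2^-$ of every filling with $H_1(\,\cdot\,;\F)=0$. This is the type of inequality proved in~\cite{DME}.
\item The obstructions from real Fr\o yshov invariants~\cite{KMT,Jo} concern surfaces whose double branched cover is definite or nearly so.
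\end{enumerate}
\end{remark}

\section{Torus knots}\label{s:examples}

The following values are known; see~\cite{OSS} for $\upsilon$ and~\cite{GoM} for $\Ord$.

\begin{lemma}\label{l:torus}
The knot $T=T_{2k,2k+1}$ has
\[
\sigma(T)=-2k^2,\quad\upsilon(T)=-k^2,\quad V_0(T)=\frac{k(k+1)}2,\quad m(T)=0,\quad\Ord(T)=k,\quad\gamma_4(T)\le k.
\]
In particular $\rho(T)=k$.
\end{lemma}

\begin{proof}
The signature is computed in~\cite{GLM}, and $k$ of Batson's pinch moves~\cite{Bat} unknot $T$.

The knot $T$ is an L-space knot, so $m(T)=0$ and $\CFK(T)$ is the staircase determined by its Alexander polynomial~\cite{OSlens}. This staircase has generators $\bx_0,\dots,\bx_{2k-1}$ and $\by_1,\dots,\by_{2k-1}$, with
\[
\partial\by_i=\cU^i\bx_{i-1}+\cV^{2k-i}\bx_i,\qquad\gr_w(\bx_i)=\gr_z(\bx_{2k-1-i})=-i(i+1).
\]
Thus $-2V_0(T)=\max_i\min\{\gr_w(\bx_i),\gr_z(\bx_i)\}=-k(k+1)$.

In $\CFK'(T)$ we have
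\[
\partial\by_i=\begin{cases}t^i\,(\bx_{i-1}+t^{2k-2i}\bx_i)&\text{if }i\le k,\\ t^{2k-i}\,(\bx_i+t^{2i-2k}\bx_{i-1})&\text{if }i>k.\end{cases}
\]
The elements in brackets, together with $\bx_k$, form a basis for the span of the $\bx_i$. So
\[
\HFK'(T)\cong\F[t]\,\bx_k\oplus\bigoplus_{i=1}^{2k-1}\F[t]/(t^{\min\{i,2k-i\}}),
\]
and $\bx_k$ has degree $-k^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:torus}]
The first statement is part of Proposition~\ref{p:stretch}. For $T=T_{2k,2k+1}$, Lemma~\ref{l:torus} then gives
\[
\tfrac23(k-2)n\le n\gst(T)\le\gamma_4(nT)\le n\gamma_4(T)\le kn.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:norm}]
Call the connected sum $K$. Replacing $K$ with $-K$, we may assume that $a_j\ge0$. For $N\ge1$, write
\[
NK=J\,\#\,Na_jT_{8j,8j+1},
\]
where $J$ is a sum of copies of the knots $\pm T_{8i,8i+1}$ with $i<j$. By Lemma~\ref{l:torus}, $\Ord(J)\le4(j-1)$ whatever the value of $N$. So Theorem~\ref{t:sums} applies with $m=2j-2$.

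Each of the $Na_j$ remaining summands has $\rho-2m-2=4j-(4j-2)=2$. Hence
\[
\Big(2j-\frac12\Big)\gamma_4(NK)\ge2Na_j-10(2j-1).
\]
Dividing by $N$ and letting $N\to\infty$ gives $\gst(K)\ge a_j/j$.

So every non-trivial combination of the knots $T_{8j,8j+1}$ has positive stable genus. In particular these knots generate a free abelian group of infinite rank, on which finitely many homomorphisms to $\Q$ always have a non-trivial common kernel.
\end{proof}

The gap between $\frac23(k-2)$ and $k$ comes from Lemma~\ref{l:surgery}, where every two crosscaps add one to $b_2^+$. Theorem~\ref{t:euler} suggests that a crosscap should cost only $\frac12$ in~\eqref{e:key}. We have not been able to prove this. The obvious approach is to remove a neighbourhood of the surface, as in~\cite{Bat,GM}. It would require control of the $\Pin(2)$-equivariant Floer spectrum of a circle bundle with positive first Betti number.

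\begin{question}\label{q:sharp}
Can the term $(m+1)h$ in~\eqref{e:key} be replaced by $h/2$? This would give
\[
k-2\le\gst(T_{2k,2k+1})\le k.
\]
\end{question}

Corollary~\ref{c:torus} leaves open the two smallest knots in the family.

\begin{question}
Are $\gst(T_{2,3})$ and $\gst(T_{4,5})$ positive?
\end{question}

\end{document}
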